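# Almost-Linear Time Solvers for $\ell_p$ Contractions

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that, for every fixed $p\neq 2$, a polynomially conditioned linear system $x=Tx+b$ can be solved in almost-linear time whenever $T$ does not increase the $\ell_p$ norm. The endpoints $p=1$ and $p=\infty$ correspond to diagonal dominance. The excluded value $p=2$ corresponds to arbitrary linear systems. The algorithm sees the matrix only through $n^{o(1)}$ matrix-vector products.

We also prove that these systems have sparse approximate inverses. Neither result follows from preconditioning by a graph, as some of the systems are polynomially far from every diagonally dominant matrix.

## 1 Introduction

We present an *adaptive aggregation* algorithm for linear systems that are contractive in an $\ell_p$ norm. It departs in two ways from the fast solvers for Laplacians [ST14, JS21], connection Laplacians [KLP+16], and directed Laplacians and M-matrices [CKP+17, AJSS19].

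1. It works for every $p\ne2$. The matrices just listed are diagonally dominant after a scaling, which is the case $p\in\{1,\infty\}$. The case $p=2$ is the general linear system problem. There, the best bound for polynomially conditioned $n\times n$ matrices with $m=\widetilde O(n)$ nonzero entries is $\widetilde O(mn)$, due to Kelner [Kel26] after work of Peng and Vempala [PV21]. To our knowledge, only such general-purpose bounds were available at the intermediate exponents. We obtain $m^{1+o(1)}$ for each of them.

2. It needs no underlying graph. It never reads an entry of the matrix, and it succeeds on matrices that have no good diagonally dominant preconditioner. The price is a subpolynomial overhead, so on Laplacians it is slower than the specialized solvers.

Kyng, Lee, Peng, Sachdeva and Spielman [KLP+16] extended fast solvers to connection Laplacians, for which spanning trees are of no use. Kyng and Zhang [KZ17] then showed that several apparently mild further extensions are as hard as general linear systems. Our result locates the boundary on the scale of $\ell_p$ norms: only the Euclidean norm is left out.

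The property of a Laplacian that we generalize is that applying a Lipschitz function to the entries of a vector does not increase its energy by much. We prove that contractivity in $\ell_p$, for $p\neq2$, forces a weak form of this property on an associated Hermitian matrix. The weak form lets us cut any vector of slowly converging errors into pieces without adding much energy. These pieces become the columns of a sparse approximate inverse.

The closest earlier algorithms recover Laplacians from matrix-vector products. Jambulapati et al. [JLM+23] solve systems that are spectrally close to an unknown Laplacian in $\widetilde O(n^2)$ time. Jambulapati, Li and Tian [JLT25] sparsify an exact Laplacian with $n^{o(1)}$ products in almost-linear time. As in the latter work, we hash a sketched embedding and gradually remove a multiple of the identity. Building a coarse space from the errors of the current solver is the idea of adaptive multigrid [BFM+04], and our outer recursion is modeled on [CKP+17]. In analysis, the rigidity of $\ell_p$ contractions is classical [And66], and $L^p$-contractivity is a standard hypothesis on differential operators [CM05].

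### 1.1 Contractions and Accretive Matrices

Our matrices are indexed by a set $V$ of $n$ vertices, each carrying $r$ coordinates. We treat $r$ as a constant, and the reader may take $r=1$. For $Y\in\mathbb C^{nr\times d}$, let $Y_i\in\mathbb C^{r\times d}$ be the block row at vertex $i$, and let $|Y_i|$ be its Frobenius norm. For $1\le p\le\infty$ and positive weights $w$ on $V$, put
$$\|Y\|_{p,w}=\big\|(w_i|Y_i|)_{i\in V}\big\|_p .$$
An unadorned $\|\cdot\|$ is the Euclidean norm of a vector or the spectral norm of a matrix.

**Definition 1.1.** A matrix $T$ is a *$p$-contraction*, with weights $w$, if $\|TY\|_{p,w}\le\|Y\|_{p,w}$ for all $d$ and $Y$. A matrix $A$ is *$p$-accretive*, with weights $w$, if $(I+tA)^{-1}$ exists and is such a contraction for all $t>0$.

When $r=1$ it suffices to check $d=1$ (Fact 2.1). With unit weights, the first condition is then just $\|T\|_{p\to p}\le1$. If $T$ is a $p$-contraction, then $I-T$ is $p$-accretive by the triangle inequality.

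By looking at the vertex that maximizes $|Y_i|$, one sees that $A$ is $\infty$-accretive if
$$\tfrac12(A_{ii}+A_{ii}^*)\succeq\sum_{j\ne i}\|A_{ij}\|\,I\qquad\text{for all } i.$$
This includes the block diagonally dominant matrices of [KLP+16] and their non-Hermitian analogs. With weights, it includes nonsingular M-matrices. In contrast, $\left(\begin{smallmatrix}0&M\\-M^*&0\end{smallmatrix}\right)$ is $2$-accretive for every matrix $M$.

Throughout, $\theta=|1-2/p|$ is positive, and $N$ is a sufficiently large upper bound on $nr$, $1/\theta$ and $\max w/\min w$. We set
$$L=\log N,\qquad \Gamma=\exp\!\big(L^{1/2}\log^{1/2}(L/\theta)\big),\qquad K=\exp\!\big(L^{3/4}\log^{1/4}(L/\theta)\big).$$
Both $\Gamma$ and $K$ are $N^{o(1)}$ when $p$ is fixed, and more generally when $\theta=N^{-o(1)}$.

An algorithm has *cost* $s$ if it multiplies the input matrix or its adjoint by $O(s)$ vectors and performs $O(ns)$ other operations. We count operations on exact real numbers, including elementary functions and sampling. The algorithms are given $N$ and $\theta$, but not $w$. Our main results follow.

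**Theorem 1.2 (Solver).** *Let $p\ne2$, and let $A$ be $p$-accretive with $\|A\|\le1$ and $\|A^{-1}\|\le N$. There is a randomized algorithm of cost $K^{O(1)}\log(1/\epsilon)$ that, given $b$ and $0<\epsilon\le1/2$, with high probability returns an $x$ such that*
$$\|x-A^{-1}b\|\le\epsilon\|A^{-1}b\|.$$

If $p$ is fixed, $N=n^{O(1)}$ and $A$ has $m$ nonzero entries, the running time is $m^{1+o(1)}\log(1/\epsilon)$.

The condition $\theta=N^{-o(1)}$ is exactly the range in which subpolynomial cost is possible. Positive definite systems of condition number $\kappa$ and dimension $\kappa^{O(1)}$ require $\kappa^{1/2-o(1)}$ products to solve to inverse-polynomial accuracy [BHSW20, DEM26]. If $I/\kappa\preceq A\preceq I$, then $\|I-A\|_{p\to p}\le n^{\theta/2}(1-1/\kappa)$, so $A$ is $p$-accretive once $\theta\le 2/(\kappa\log n)$. Hence $\theta=N^{-\delta}$ forces $N^{\Omega(\delta)}$ products.

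**Theorem 1.3 (Sparse Approximate Inverses).** *Let $T$ be a $p$-contraction with $p\neq2$, let $N^{-O(1)}\le\eta\le1/2$, and let $A=I-(1-\eta)T$. There are a diagonal matrix $I\preceq D\preceq N^{O(1)}I$ and a matrix $F$, with $nr$ rows and $\Gamma^{O(1)}$ nonzero entries per row, such that*
$$F^*DAD^{-1}F$$
*has rank $nr$ and all its nonzero singular values lie in $[\Gamma^{-O(1)},\Gamma^{O(1)}]$. Moreover, $\|F\|\le N^{O(1)}$, and $D$ and $F$ can be found with high probability at cost $(\Gamma/\eta)^{O(1)}$.*

The last theorem shows that these results do not reduce to preconditioning by a graph. The matrices $H$ in it include all diagonal scalings of Hermitian diagonally dominant matrices.

**Theorem 1.4 (Separation).** *For $n=2^k$ there is a symmetric positive definite $3$-accretive matrix $A$ of dimension $n+1$, with $O(n)$ nonzero entries and condition number $n^{O(1)}$, that has the following property. If $H$ is a sum of positive semidefinite matrices each supported on two coordinates, and $A\preceq H\preceq\kappa A$, then $\kappa=\Omega(n^{0.19})$.*

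Section 3 derives Theorems 1.2 and 1.3 from three ingredients. The appendices prove those ingredients and Theorem 1.4.

## 2 Background

We write $\operatorname{Re}M=(M+M^*)/2$ and $\langle X,Y\rangle=\operatorname{tr}Y^*X$. For positive definite $U$, the *energy* of $Y$ is $\|Y\|_U^2=\langle UY,Y\rangle$. A function $h$ on $V$ acts on $Y$ by multiplying $Y_i$ by $h_i$. We write $|Y|$ for the function $i\mapsto|Y_i|$. Hidden constants may depend on $r$ and on the exponents in hypotheses of the form $N^{O(1)}$, but not on $p$.

**Fact 2.1.** *(a) $T$ is a $p$-contraction with weights $w$ if and only if $T^*$ is a $p'$-contraction with weights $1/w$, where $1/p+1/p'=1$. The exponents $p$ and $p'$ have the same $\theta$.*

*(b) If $r=1$, it suffices to check Definition 1.1 on vectors, and on real vectors if $T$ is real.*

Part (a) is Hölder duality. For (b), apply the vector inequality to $Y\xi$ for a Gaussian $\xi$ and average $p$-th powers. When $p=\infty$, maximize over unit vectors $\xi$ instead. In the real case, identify $\mathbb C^d$ with $\mathbb R^{2d}$.

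**Fact 2.2.** *Let $f$ and $g$ be analytic near the disk $|z|\le\rho$ and satisfy $|g|\le\operatorname{Re}f$ on it. If $\|T\|\le\rho$ and $W=\operatorname{Re}f(T)\succ0$, then $\|W^{-1/2}g(T)W^{-1/2}\|\le2$.*

Indeed, von Neumann's inequality implies that $\operatorname{Re}u(T)\succeq0$ whenever $\operatorname{Re}u\ge0$ on the disk. Taking $u=f-\zeta g$ for all $|\zeta|=1$ bounds the numerical radius of $W^{-1/2}g(T)W^{-1/2}$ by $1$. The norm is at most twice the numerical radius.

"With high probability" means with probability $1-N^{-c}$ for any prescribed constant $c$. The next fact is standard; see [Woo14].

**Fact 2.3.** *Let $\Xi$ have $d$ columns and independent complex Gaussian entries of variance $1/d$. Let $M$ be fixed. Each of the following holds with high probability, for suitable constants.*

1. *If $d=1$, then $\|M\Xi\|\le O(\sqrt L)\|M\|_F$.*
2. *If $d=\Omega(L/\epsilon^2)$, then $\|M\Xi\|_F=(1\pm\epsilon)\|M\|_F$.*
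3. *If $M$ has $nr$ rows and $d=\Omega(sL)$, then $\|\lambda M\|\le2\|\lambda M\Xi\|$ for all row vectors $\lambda$ with at most $s$ nonzero entries.*

Our algorithms make $N^{O(1)}$ Gaussian draws, and each draw has the properties we need with high probability given the past. We analyze the process in which every draw is conditioned on having them. By a union bound, this process can be coupled to agree with the actual algorithm with high probability.

## 3 Overview of the algorithms

We first scale a $p$-contraction so that it is nearly a contraction in $\ell_2$ as well. We then pass to a Hermitian matrix whose energy is stable under certain nonlinear maps, and learn a sparse approximate inverse of that matrix. This costs a polynomial in the condition number. A recursion on shifts removes that dependence.

### 3.1 Balancing

Johnson and Jones [JJ78] proved that a bounded operator on $L_p$ becomes bounded on $L_2$ after a change of density. Appendix A proves the following nearly isometric and algorithmic version.

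**Lemma 3.1.** *Let $T$ be a $p$-contraction with $p\ne2$, and let $N^{-O(1)}\le\delta\le1/2$. At cost $(L/\delta)^{O(1)}$ we can find, with high probability, a function $D:V\to[1,N^{O(1)}]$ with $\|DTD^{-1}\|\le1+\delta$.*

### 3.2 Stable Energies

The following definition records all that we use about the Hermitian matrix.

**Definition 3.2.** For $C\geq 2$, a positive definite $U$ is *$C$-stable* if, for all $Y$ and $Z$ with $nr$ rows, all $h:V\to\mathbb C$ with $|h|\le1$, and all integers $k\ge2$,
$$\|h^kY\|_U\le Ck^2\big(\|Y\|_U+\|hY\|_U\big),\tag{1}$$
$$\big\|\log\!\big(1+|Z|^2/|Y|^2\big)\,Y\big\|_U\le C\big(\|Y\|_U+\|Z\|_U\big).\tag{2}$$
The logarithm is taken to be zero where $Y_i=0$.

The identity is $2$-stable because $\log(1+u^2)\le2u$. Sums and positive multiples of $C$-stable matrices are $C$-stable, by Minkowski's inequality. If $U$ is $C$-stable and $U/2\preceq U'\preceq2U$, then $U'$ is $2C$-stable.

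The Hermitian part of $I-T$ can be a poor preconditioner for $I-T$. Following Kato [Kat61], we take a fractional power first.

**Lemma 3.3.** *Let $T$ be a $p$-contraction with $p\neq2$ and weights in $[N^{-O(1)},N^{O(1)}]$. Suppose that $\|T\|\le1-\eta$, where $\eta\ge N^{-O(1)}$. Put $A=I-T$ and $U=\operatorname{Re}A^{1-1/L}$. Then*

1. *$\eta I\preceq U\preceq2I$;*
2. *$\|U^{-1/2}AU^{-1/2}\|$ and $\|U^{1/2}A^{-1}U^{1/2}\|$ are $O(L)$;*
3. *$U$ is $O(L^2/\theta)$-stable.*

Part 3 is where $p\neq2$ is essential. The two contraction properties make a certain harmonic function nonnegative on a strip of width $\theta$. Harnack's inequality then bounds the energy of $Y\log|Y|$. The proof is in Appendix B.

### 3.3 Adaptive Aggregation

Stability lets us separate rows that point in different directions, at small cost in energy. Appendix C proves the following.

**Lemma 3.4.** *Let $U$ be $C$-stable, and let $Y$ have $d$ columns. With $dL^{O(1)}$ operations per vertex, we can draw functions $\phi_a:V\to[0,e]$ with disjoint supports such that*

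1. *$\mathbb E\sum_a\phi_a=1$ at every vertex;*
2. *if $i$ and $j$ lie in the same support, then $\|Y_iY_j^*\|_F^2\ge|Y_i|^2|Y_j|^2/(2r)$;*
3. *$\mathbb E\sum_a\|\phi_aY\|_U^2\le C_1\|Y\|_U^2$, where $C_1=(CL)^{O(1)}$.*

We apply this lemma to a sketch of the errors of the current solver. Before cutting, we project out the heavy directions, of which there are at most $R\approx\Gamma$. Each projection yields one column of the approximate inverse. By part 2, every piece then carries only an $O(1/R)$ fraction of the squared Frobenius norm, and we recurse on the pieces.

After $J=O(L/\log R)$ levels, what remains is negligible. Meanwhile the energy has grown by only $C_1^J=\Gamma^{O(1)}$. Appendix D turns this into an algorithm.

**Theorem 3.5.** *Let $U$ be $(L/\theta)^{O(1)}$-stable, with eigenvalues in $[N^{-O(1)},N^{O(1)}]$. At cost $\Gamma^{O(1)}$ we can find, with high probability, a matrix $F$ with $\Gamma^{O(1)}$ nonzero entries per row such that*
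$$\tfrac14U^{-1}\preceq FF^*\preceq\Gamma^{O(1)}U^{-1}.$$

### 3.4 Sparse Approximate Inverses

*Proof of Theorem 1.3.* Normalize the weights to lie in $[1,N]$, and apply Lemma 3.1 with $\delta=\eta/2$. The matrix $T'=(1-\eta)DTD^{-1}$ has norm at most $1-\eta/2$ and is a $p$-contraction with weights $w/D$. Let $U$ be given by Lemma 3.3 for $T'$, and write $A'=I-T'=DAD^{-1}$.

Truncating the binomial series of $(I-T')^{1-1/L}$ after $O(L/\eta)$ terms gives a Hermitian $U'$ with $U/2\preceq U'\preceq2U$. We can multiply by $U'$ at cost $O(L/\eta)$. Apply Theorem 3.5 to $U'$ to get $F$, and put $E=U^{1/2}F$. Then $\frac18I\preceq EE^*\preceq\Gamma^{O(1)}I$, and
$$F^*A'F=E^*\big(U^{-1/2}A'U^{-1/2}\big)E .$$
The theorem follows from parts 1 and 2 of Lemma 3.3. ∎

Let $M=F^*A'F$. Since $F$ has full row rank, $A^{-1}=D^{-1}FM^+F^*D$. For a suitable $\tau=\Gamma^{-O(1)}$,
$$M^+=\tau\sum_{j\ge0}(I-\tau M^*M)^jM^*,$$
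and the terms decay at rate $1-\Gamma^{-O(1)}$. Truncating the series gives the following.

**Corollary 3.6.** *In Theorem 1.3, preprocessing of cost $(\Gamma/\eta)^{O(1)}$ yields a linear operator that approximates $A^{-1}$ to any prescribed error $N^{-O(1)}$. This operator and its adjoint can be applied at cost $\Gamma^{O(1)}$.*

### 3.5 The main algorithm

The cost of applying the operator in Corollary 3.6 does not depend on $\eta$. We use it to divide a shift by $K$ at each step.

*Proof of Theorem 1.2.* Let $\|M\|_\bullet$ be the operator norm of $M$ with respect to $\|\cdot\|_{p,w}$, taking the supremum over $d$. It is within a factor $N^2$ of $\|M\|$. Set
$$\eta=1/K,\qquad\lambda_j=2K^{-j},\qquad S_j=\lambda_j(\lambda_jI+A)^{-1}.$$
Each $S_j$ is a $p$-contraction. Since $\lambda_{j+1}I+A=(\lambda_jI+A)(I-(1-\eta)S_j)$, we have $S_{j+1}=\Phi(S_j)$, where
$$\Phi(T)=\eta T\big(I-(1-\eta)T\big)^{-1}=\sum_{k\ge1}\eta(1-\eta)^{k-1}T^k .$$
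The series shows that $\Phi$ maps $p$-contractions to $p$-contractions, and that it is $K$-Lipschitz on them in $\|\cdot\|_\bullet$.

Let $h$ be the first index with $\lambda_h\le1/(10N)$. Then $h=O(L/\log K)$ and $K^h\le20NK=N^{O(1)}$. Fix $\epsilon_0=N^{-c}$ for a large constant $c$. We construct $p$-contractions $T_0,\dots,T_h$ with
$$\|T_0-S_0\|_\bullet\le\epsilon_0,\qquad\|T_{j+1}-\Phi(T_j)\|_\bullet\le\epsilon_0 .$$
For $T_0$ we use $O(L)$ terms of the Neumann series of $(I+A/2)^{-1}$. For $T_{j+1}$ we apply Corollary 3.6 to $T_j$. In both cases we approximate to error $\epsilon_0/2$ and then multiply by $1-\epsilon_0/2$, which makes the result an exact $p$-contraction.

By induction, $\|T_h-S_h\|_\bullet\le2K^h\epsilon_0$. Let $Z=T_h/\lambda_h$. Then
$$I-ZA=S_h+(S_h-T_h)A/\lambda_h .$$
The first term has norm at most $\lambda_hN/(1-\lambda_hN)\le1/9$. The second has norm at most $1/3$ if $c$ is large enough. So each step of the iteration $x\leftarrow x+Z(b-Ax)$, started at zero, at least halves the error.

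A product with $T_{j+1}$ or its adjoint uses $\Gamma^{O(1)}$ products with $T_j$ and $T_j^*$, and $n\Gamma^{O(1)}$ other operations. In terms of $A$, a product with any $T_j$ therefore has cost $\Gamma^{O(h)}$. Constructing all the $T_j$ has cost $K^{O(1)}\Gamma^{O(h)}$. Finally, $\log^2K=L\log\Gamma$, so $\Gamma^{O(h)}=K^{O(1)}$. ∎

## 4 Summary

Polynomially conditioned linear systems that are contractive in $\ell_p$ can be solved in almost-linear time for every fixed $p\ne2$. The class contains the diagonally dominant systems and is not reducible to them by spectral approximation.

Earlier solvers exploit a graph through its trees, its sparsifiers or its Schur complements. Here that role is played by the two inequalities of Definition 3.2, and the aggregates are learned from the errors of the solver itself.

We do not know whether the overhead can be made polylogarithmic, and we have not analyzed the algorithm in finite precision.

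## A Balancing

In this section we prove Lemma 3.1. We first show that a good scaling exists.

**Lemma A.1.** *In the setting of Lemma 3.1, there is an $x\in[0,\Lambda]^V$, with $\Lambda=O(L)$, such that $\|e^xTe^{-x}\|\le e^{\delta/4}$.*

*Proof.* By Fact 2.1 we may assume $p>2$. Conjugating by $w$, we may assume that the weights are $1$. Let $\mathcal A$ be the set of nonnegative functions $a$ on $V$ with $\|a\|_{1/\theta}\le1$. As $1/\theta$ is conjugate to $p/2$, every $a\in\mathcal A$ and every $Y$ satisfy
$$\sum_ia_i|(TY)_i|^2\le\|TY\|_{p,1}^2\le\|Y\|_{p,1}^2=\max_{a'\in\mathcal A}\sum_ia'_i|Y_i|^2 .$$
The two sums are linear in $YY^*$. The minimax theorem, applied to $\mathcal A$ and the positive semidefinite matrices of trace one, gives a single $a'\in\mathcal A$ with $T^*aT\preceq a'$.

Iterate this from $a^{(0)}\equiv1/n$ to obtain $a^{(1)},a^{(2)},\dots$, and set $a=\sum_{k\ge0}(1+\delta/2)^{-k}a^{(k)}$. Then $T^*aT\preceq(1+\delta/2)a$ and $1/n\le a\le3/\delta$. Take $e^x=\sqrt{na}$. ∎

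*Proof of Lemma 3.1.* We may assume $T\neq0$. Let $k$ be the least even integer exceeding $4L/\delta$. For $X=e^xTe^{-x}$, let
$$f(x)=\tfrac1{2k}\log\operatorname{tr}(X^*X)^k$$
be the logarithm of the Schatten $2k$-norm. Then $\log\|X\|\le f(x)\le\log\|X\|+\delta/8$. By Lemma A.1, it suffices to minimize $f$ over $[0,\Lambda]^V$ to within $\delta/8$, since $e^{\delta/2}\le1+\delta$.

As in [SO90], $f$ is convex. To see this, apply the three lines theorem to $z\mapsto e^{zu}Xe^{-zu}$ for a real function $u$.

Along a direction $u$ with $\|u\|_\infty\le1$, the first two derivatives of $X$ are $[u,X]$ and $[u,[u,X]]$. Their Schatten norms are at most $2$ and $4$ times that of $X$. By Hölder's inequality, the second derivative of the trace is at most $16k^2$ times the trace. So $f''\le8k$ along $u$. The gradient is
$$\partial_if=\frac{\operatorname{tr}\big[(XX^*)^k\big]_{ii}-\operatorname{tr}\big[(X^*X)^k\big]_{ii}}{\operatorname{tr}(X^*X)^k},$$
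a difference of two probability vectors. The terms in the numerator are the squared norms of the block rows of $(XX^*)^{k/2}$ and $(X^*X)^{k/2}$. By Fact 2.3, we can compute an estimate $g$ with $\|g-\nabla f\|_1\le\delta/(32\Lambda)$ at cost $(L/\delta)^{O(1)}$.

We now use the Frank–Wolfe method. Let $v$ be a corner of the box that minimizes $g^Tv$, and replace $x$ by $x+\tau(v-x)$, where $\tau=\delta/(128k\Lambda^2)$. The optimality gap $\Delta$ becomes at most
$$(1-\tau)\Delta+\tau\delta/32+4k\Lambda^2\tau^2=(1-\tau)\Delta+\tau\delta/16 .$$
Initially $\Delta\le2\Lambda$, so $O(\tau^{-1}\log(\Lambda/\delta))$ steps suffice. ∎

## B Stability of the Energy

In this section we prove Lemma 3.3. Put $\alpha=1-1/L$ and $B=A^\alpha$, so that $U=\operatorname{Re}B$. By the binomial series, $B=I-T_\alpha$, where $T_\alpha$ is a convex combination of $T,T^2,\dots$. Thus $T_\alpha$ is a $p$-contraction with the same weights as $T$, and $\|T_\alpha\|\le1-\eta$. This proves part 1.

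### B.1 Comparing $A$ with $U$

On the disk $|z|\le1-\eta$ we have $|\arg(1-z)|\le\pi/2$ and $|1-z|^{\pm1/L}=O(1)$. Since $\cos(\alpha\pi/2)\ge1/L$,
$$|1-z|^{\pm\alpha}\le L\operatorname{Re}(1-z)^{\pm\alpha},\qquad|1-z|^{\pm1}\le O(L)\operatorname{Re}(1-z)^{\pm\alpha}.$$
With the plus signs, Fact 2.2 gives $\|U^{-1/2}AU^{-1/2}\|=O(L)$ and
$$|\langle BX,Y\rangle|\le2L\,\|X\|_U\|Y\|_U .\tag{3}$$
With the minus signs, it gives $\|W^{-1/2}A^{-1}W^{-1/2}\|=O(L)$ for $W=\operatorname{Re}B^{-1}$. Write $B=U^{1/2}(I+\mathrm iH)U^{1/2}$ with $H$ Hermitian. Then
$$0\prec W=U^{-1/2}(I+H^2)^{-1}U^{-1/2}\preceq U^{-1},$$
and part 2 follows.

### B.2 The Logarithmic Estimate

The map in the next lemma is that of Kalton and Peck [KP79]. It arises by differentiating the scale of $\ell_p$ norms, as in the commutator theorem of Rochberg and Weiss [RW83]. Their theorem controls an $\ell_p$ norm, whereas we need to control the energy.

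**Lemma B.1.** *There is a positive function $\omega$ on $V$ such that the map $\Omega(Y)=\log(\omega|Y|)\,Y$ satisfies $\|\Omega(Y)\|_U\le C_0=O(L^2/\theta)$ whenever $\|Y\|_U\le1$. Here $\Omega(Y)_i=0$ if $Y_i=0$.*

*Proof.* Replacing $T$ by $T^*$ does not change $U$, so we may assume $p>2$. Let $\omega=w^{1/\theta}$. We first treat a matrix $X$ with $\|X\|_U\le2$ and $|X_i|\ge(2n)^{-1/2}$ for all $i$.

Let $c=\theta/(aL)$ for a large constant $a$, and define
$$s=\frac{\log(\omega|X|)}{1-c},\qquad Y(z)=e^{(c-z)s}X,\qquad f(z)=\langle BY(z),Y(-\bar z)\rangle .$$
The function $f$ is entire and is bounded on the strip $0\le\operatorname{Re}z\le\theta$. As $|s|=O(L/\theta)$, part 1 gives
$$\|Y(z)\|_U\le N^{O(1)}\|X\|_U\qquad\text{for }|\operatorname{Re}z|\le\theta,\tag{4}$$
with an exponent that does not depend on $a$.

On the left edge of the strip, $-\bar z=z$, so $\operatorname{Re}f(z)=\|Y(z)\|_U^2$.

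For the right edge, let $y=|Y(0)|$, and note that $\omega y=e^s$. When $\operatorname{Re}z=\theta$,
$$w\,|Y(z)|=y^{2/p},\qquad w^{-1}|Y(-\bar z)|=y^{2/p'},\qquad\langle Y(z),Y(-\bar z)\rangle=\sum_iy_i^2 .$$
Since $T_\alpha$ is a $p$-contraction, Hölder's inequality gives $|\langle T_\alpha Y(z),Y(-\bar z)\rangle|\le\sum_iy_i^2$. So $\operatorname{Re}f\ge0$ on the right edge.

Consider the harmonic function $H=\operatorname{Re}f+\|X\|_U^2$ and the two subharmonic functions
$$\big\|e^{-z/c}\,Y(z)\big\|_U^2\qquad\text{and}\qquad\big\|e^{-\bar z/c}\,Y(-\bar z)\big\|_U^2 .$$
On the left edge, both equal $\operatorname{Re}f$. On the right edge, both are at most $\|X\|_U^2$, by (4) and the choice of $a$. All three functions are bounded on the strip. By the maximum principle, both subharmonic functions are at most $H$ throughout the strip. In particular, $H\ge0$.

Taking $z=c$ gives $\|Y(-c)\|_U\le e\sqrt{H(c)}$. Since $Y(c)=X$, inequality (3) yields
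$$H(c)\le2eL\,\|X\|_U\sqrt{H(c)}+\|X\|_U^2 .$$
Hence $H(c)=O(L^2)$.

The disk $|z-c|\le c$ lies in the strip. By Harnack's inequality, on the circle $|z-c|=c/2$ we have
$$\|Y(z)\|_U^2\le e^3H(z)\le3e^3H(c).$$
Cauchy's estimate now gives $\|sX\|_U=\|Y'(c)\|_U=O(L/c)$. Therefore $\|\Omega(X)\|_U=O(L^2/\theta)$.

Finally, let $\|Y\|_U\le1$. Form $X$ by appending to $Y$ a column whose blocks all have norm $(2n)^{-1/2}$. Then $\|X\|_U^2\le2$, so the case above applies. The original columns of $\Omega(X)$ differ from $\Omega(Y)$ by $\log(|X|/|Y|)Y$. Each block of this difference has norm at most $(2n)^{-1/2}$, because $\log(1+u^2)\le2u$. So the difference has $U$-norm at most $1$. ∎

### B.3 Proof of Stability

Both inequalities in Definition 3.2 are homogeneous, so we may normalize.

For (2), assume $\|Y\|_U+\|Z\|_U=1$, and let $[Y,Z]$ be the concatenation. The first group of columns of $\Omega([Y,Z])$, minus $\Omega(Y)$, equals $\frac12\log(1+|Z|^2/|Y|^2)Y$. So (2) holds with constant $4C_0$.

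For (1), assume $\|Y\|_U+\|hY\|_U=1$. For $|\zeta|=1$, the matrix
$$\Omega\big((1+\zeta h)Y\big)=(1+\zeta h)\,\Omega(Y)+(1+\zeta h)\log|1+\zeta h|\;Y$$
has $U$-norm at most $C_0$. Hence so does each of its Fourier coefficients in $\zeta$. From
$$\log|1+u|=\sum_{j\ge1}\frac{(-1)^{j+1}}{2j}\big(u^j+\bar u^j\big),$$
the coefficient of $\zeta^k$ for $k\ge2$ is $\frac{(-1)^k}{2k(k-1)}h^kY$. At vertices where $|h_i|=1$, this formula holds by continuity. So (1) holds with constant $2C_0$, which completes the proof of Lemma 3.3. ∎

## C Constructing Cutoffs

In this section we prove Lemma 3.4. We begin with two consequences of (1).

**Lemma C.1.** *Let $U$ be $C$-stable.*

1. *If the vectors $\psi_a$ are supported on disjoint sets of vertices, then $\|\sum_a\psi_a\|_U\le8C\big(\sum_a\|\psi_a\|_U^2\big)^{1/2}$.*
2. *If $s$ is a real function with $|s|\le k$ and $\|sY\|_U\le k\|Y\|_U$ for an integer $k\ge2$, then $\|e^{\mathrm is}Y\|_U\le O(C^2k^2)\|Y\|_U$.*

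*Proof.* For part 1, choose independent uniform complex numbers $\zeta_a$ of modulus one. Let $Y=\sum_a\zeta_a^2\psi_a$, and let $h$ equal $\bar\zeta_a$ on the support of $\psi_a$ and zero elsewhere. Then $h^2Y=\sum_a\psi_a$. Both $Y$ and $hY$ have expected energy $\sum_a\|\psi_a\|_U^2$. Apply (1) with $k=2$ and take expectations.

For part 2, let $h=s/k$. By (1), $\|h^jY\|_U\le2Cj^2\|Y\|_U$ for all $j\ge2$. Summing the exponential series gives $\|e^{\mathrm ih}Y\|_U\le O(C)\|Y\|_U$. Now apply (1) to the function $e^{\mathrm ih}$. ∎

*Proof of Lemma 3.4.* We use a smooth version of hashing into a randomly shifted grid [DIIM04]. Draw $\nu=\Theta(L)$ standard complex Gaussian vectors $\xi_1,\dots,\xi_\nu\in\mathbb C^d$. Define $z:V\to\mathbb R^\nu$ by
$$z_l=\log\big(1+|Y\xi_l|^2/|Y|^2\big).$$
By Fact 2.3 and (2), with high probability every $l$ satisfies
$$|z_l|\le O(L),\qquad\|z_lY\|_U\le O(C\sqrt L)\,\|Y\|_U .\tag{5}$$

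Suppose that $i$ and $j$ violate the inequality in part 2. Then $Y_i$ and $Y_j$ are nonzero. The matrices $\rho_i=Y_i^*Y_i/|Y_i|^2$ and $\rho_j=Y_j^*Y_j/|Y_j|^2$ have trace one and rank at most $r$, and $\operatorname{tr}\rho_i\rho_j<1/(2r)$. Hence $\|\rho_i-\rho_j\|_F^2\ge1/r$.

By unitary invariance we may regard $\rho_i$ and $\rho_j$ as acting on $\mathbb C^{2r}$, where such pairs form a compact set. The quantity
$$\mathbb E\min\big\{1,\ |\log(1+\xi^*\rho_i\xi)-\log(1+\xi^*\rho_j\xi)|\big\}$$
is continuous and positive on that set. So it is at least $2\sigma$ for some $\sigma>0$ that depends only on $r$. Each coordinate of $z$ thus separates $i$ from $j$ by more than $\sigma$ with probability at least $\sigma$. With high probability, every violating pair is separated in some coordinate. We fix Gaussian vectors for which this and (5) hold.

Choose a $C^2$ function $\beta$ supported in $(0,1)$ with
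$$\int\beta=1,\qquad0\le\beta\le1+1/\nu,\qquad|\beta''|=O(\nu^2).$$
Let $\varphi(x)=\prod_l\beta(x_l)$, so that $\varphi\le e$. For a uniform $\tau\in[0,1]^\nu$ and each $a\in\mathbb Z^\nu$, set
$$\phi_a=\varphi(z/\sigma-\tau-a).$$
The supports are disjoint, and we find the nonempty ones by sorting. Part 1 holds because $\int\varphi=1$. Part 2 holds because each support lies in a cube of side $\sigma$.

For part 3, Plancherel's theorem gives
$$\mathbb E\sum_a\|\phi_aY\|_U^2=\int_{\mathbb R^\nu}\|\varphi(z/\sigma-x)Y\|_U^2\,dx=\int_{\mathbb R^\nu}|\hat\varphi(t)|^2\,\big\|e^{2\pi\mathrm i\,t\cdot z/\sigma}Y\big\|_U^2\,dt .$$
By (5), part 2 of Lemma C.1 applies with $k=O(CL)(1+\|t\|_1)$. So the last squared norm is at most $(CL)^{O(1)}(1+\|t\|_1)^4\|Y\|_U^2$. To finish, note that
$$(1+\|t\|_1)^4\le(\nu+1)^3\Big(1+\sum_lt_l^4\Big),\qquad\int|\hat\varphi|^2\le e,\qquad\int t_l^4|\hat\varphi|^2=O(\nu^4).\qquad∎$$

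## D Learning an Approximate Inverse

In this section we prove Theorem 3.5. Let $U$ be $C$-stable with $C=(L/\theta)^{O(1)}$. Set $R=\lceil\Gamma\rceil$ and $J=\lceil aL/\log R\rceil$ for a large constant $a$. Then $C$, $R$, $J$ and $C_1^J$ are all $\Gamma^{O(1)}$.

The following routine outputs a list of sparse vectors. We call its argument $Y$ a *piece*, and we store each piece only on its support.

> **Decompose**$(Y,j)$
>
> 1. If $j=J$, discard $Y$ and return. Otherwise set $\mu=\|Y\|_F^2$.
> 2. While $Y$ has a nonzero row $y$ such that $v=y^*/\|y\|$ satisfies $\|Yv\|^2>\mu/R$: output $\psi=Yv$, and set $Y\leftarrow Y-\psi v^*$.
> 3. Draw cutoffs $\phi_a$ for $Y$ by Lemma 3.4, and call Decompose$(\phi_aY,\,j+1)$ for each nonempty support.

**Lemma D.1.** *Run Decompose$(X,0)$ on a matrix $X$ with $d$ columns. This takes $n(d\Gamma)^{O(1)}$ operations, and the following hold.*

1. *The outputs fall into at most $RJ$ classes, and the vectors in each class are supported on disjoint sets of vertices.*
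2. *$\mathbb E\sum_\psi\|\psi\|_U^2\le JC_1^J\|X\|_U^2$.*
3. *The sum $E$ of the discarded pieces satisfies $\|E\|_F^2\le n(15r/R)^J\|X\|_F^2$.*

*Proof.* Each pass through Step 2 reduces $\|Y\|_F^2$ by more than $\mu/R$, so a piece makes fewer than $R$ passes. A pass takes $O(d^2)$ operations per row, using the matrix $Y^*Y$. The pieces at one depth have disjoint supports. This gives the running time. Grouping the outputs by depth and by pass gives part 1.

Step 2 multiplies $Y$ on the right by an orthogonal projection, so
$$\|Y\|_U^2=\|\psi\|_U^2+\|Y-\psi v^*\|_U^2 .$$
Step 3 multiplies the expected total energy by at most $C_1$. This gives part 2.

For part 3, consider $Y$ after Step 2. Let $S$ be the support of some $\phi_a$ with $\phi_aY\ne0$, and choose $j\in S$ with $Y_j\ne0$. By part 2 of Lemma 3.4 and the stopping rule in Step 2,
$$\sum_{i\in S}|Y_i|^2\le\frac{2r}{|Y_j|^2}\sum_{\text{rows }y\text{ of }Y_j}\|Yy^*\|^2\le\frac{2r\mu}R .$$
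So $\|\phi_aY\|_F^2\le2e^2r\mu/R\le15r\mu/R$. There are at most $n$ discarded pieces, and their supports are disjoint. ∎

We can afford to decompose only a sketch of the error matrix. The next lemma shows that the result also applies to the full matrix, because the decomposition uses only sparse combinations of rows.

**Lemma D.2.** *Let $G$ be an $nr\times nr$ matrix. Let $Q$ have $n\Gamma^{O(1)}$ columns and satisfy $U/2\preceq QQ^*\preceq2U$. With $\Gamma^{O(1)}$ products by $G$ and $Q$, and $n\Gamma^{O(1)}$ other operations, we can draw a matrix $F$ with at most $RJ$ nonzero entries per row such that*
$$F^*UF\preceq I,\qquad\mathbb E\|F^*UG\|_F^2\ge\gamma\|G\|_U^2,\qquad\text{where }\gamma=\Gamma^{-O(1)} .$$

*Proof.* Let $X=G\Xi$ for a Gaussian sketch $\Xi$ with $O(RJL)$ columns. By Fact 2.3, we may assume that $\|X\|_U\le2\|G\|_U$ and that
$$\|\lambda G\|\le2\|\lambda X\|\quad\text{for all }\lambda\text{ with at most }RJ+1\text{ nonzero entries.}\tag{6}$$
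Run Decompose$(X,0)$.

For the analysis, write each piece as $Y=PX$, starting from $P=I$. In Step 2 we have $v^*=\lambda_\psi X$, where $\lambda_\psi$ is a multiple of a row of $P$, and $P$ becomes $P-\psi\lambda_\psi$. In Step 3, $P$ becomes $\phi_aP$. By induction, each row of $P$ is supported on its own index and on the indices of the rows chosen in Step 2 by this piece and its ancestors. So (6) applies to every row of every $P$, and to every $\lambda_\psi$. In particular, $\|\lambda_\psi G\|\le2$.

Let $\widehat E$ be the sum of the matrices $PG$ over the discarded pieces. By (6), $\|\widehat E\|_F\le2\|E\|_F$. The eigenvalues of $U$ are polynomially bounded above and below. So part 3 of Lemma D.1 gives $\|\widehat E\|_U\le\frac12\|G\|_U$ when the constant $a$ is large enough.

Since $\mathbb E\sum_a\phi_a=1$ at each split, induction on the depth shows that
$$G=\mathbb E\Big[\sum_\psi\psi\,(\lambda_\psi G)+\widehat E\Big].$$
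Taking the inner product with $UG$ gives
$$\|G\|_U^2\le2\,\mathbb E\sum_\psi\|\psi^*UG\|+\tfrac12\|G\|_U^2 .$$
By the Cauchy–Schwarz inequality and part 2 of Lemma D.1,
$$\mathbb E\sum_\psi\frac{\|\psi^*UG\|^2}{\|\psi\|_U^2}\ \ge\ \frac{\|G\|_U^2}{64JC_1^J}.\tag{7}$$

It remains to normalize the outputs. Compute $Q\Xi'$ for a fresh sketch $\Xi'$ with $O(L)$ columns. By Fact 2.3, each number $e_\psi=\|\psi^*Q\Xi'\|$ is within a factor $2$ of $\|\psi\|_U$. Let $F$ have the columns $\psi/(16C\sqrt{RJ}\,e_\psi)$.

Each column has $U$-norm at most $1/(8C\sqrt{RJ})$. Apply part 1 of Lemma C.1 within each class, and the Cauchy–Schwarz inequality across the classes. This gives $\|Fu\|_U\le\|u\|$ for all $u$, that is, $F^*UF\preceq I$. By (7), we may take $\gamma=(2^{16}C^2RJ^2C_1^J)^{-1}$. ∎

*Proof of Theorem 3.5.* First suppose that we can multiply by a matrix $Q$ as in Lemma D.2 at cost $\Gamma^{O(1)}$. Let $G_0=I$. For $t=1,2,\dots$, let $F_t$ be given by Lemma D.2 for $G_{t-1}$, and define implicitly
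$$G_t=(I-F_tF_t^*U)\,G_{t-1}.$$
Since $F_t^*UF_t\preceq I$, every $Y$ satisfies
$$\|(I-F_tF_t^*U)Y\|_U^2\le\|Y\|_U^2-\|F_t^*UY\|_F^2 .\tag{8}$$
Thus $\mathbb E\|G_t\|_U^2\le(1-\gamma)^t\operatorname{tr}U$. By Markov's inequality, after $t_0=O(L/\gamma)$ rounds we have $\|G_{t_0}\|_U^2\le\lambda_{\min}(U)/4$ with high probability. Then $\|G_{t_0}x\|_U\le\frac12\|x\|_U$ for all $x$.

Let $F=[F_1,\dots,F_{t_0}]$. It has at most $RJt_0$ nonzero entries per row, and $FF^*\preceq t_0U^{-1}$. For the lower bound we compare the multiplicative and additive methods, as in [Xu92]. Put $x_t=G_tx$. By (8), $\sum_t\|F_t^*Ux_{t-1}\|^2\le\|x\|_U^2$. Hence
$$\tfrac12\|x\|_U^2\le\operatorname{Re}\langle x-x_{t_0},Ux\rangle=\operatorname{Re}\sum_t\langle F_t^*Ux_{t-1},F_t^*Ux\rangle\le\|x\|_U\,\|F^*Ux\| .$$
So $UFF^*U\succeq U/4$, which means that $FF^*\succeq U^{-1}/4$. The total cost is $\Gamma^{O(1)}$.

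We now supply $Q$. Suppose that we have a matrix $F_0$ with $\Gamma^{O(1)}$ nonzero entries per row and
$$\tfrac18U^{-1}\preceq F_0F_0^*\preceq\Gamma'U^{-1},\qquad\Gamma'=\Gamma^{O(1)}.$$
Truncating the binomial series for $x^{-1/2}$ gives a real polynomial $q$ of degree $\Gamma^{O(1)}$ with $1/2\le xq(x)^2\le2$ on $[1/8,\Gamma']$. Let $Q=UF_0\,q(F_0^*UF_0)$. For $M=U^{1/2}F_0F_0^*U^{1/2}$ we have
$$QQ^*=U^{1/2}Mq(M)^2U^{1/2},$$
so $Q$ has the required properties. The bounds on the resulting $F$ do not depend on those on $F_0$.

Finally, apply this construction to the $C$-stable matrices $U+\lambda I$. Start from $\lambda=N^{O(1)}\ge\|U\|$, for which $\lambda^{-1/2}I$ is already a valid output. Halve $\lambda$ until it is below our lower bound on $\lambda_{\min}(U)$, and then set it to zero. Consecutive matrices are within a factor $2$ of each other, so the output at each stage serves as $F_0$ for the next. There are $O(L)$ stages. ∎

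## E A Matrix Far from Diagonal Dominance

In this section we prove Theorem 1.4. The example is a discrete Sobolev energy of order slightly greater than one. It is suggested by the theorem of Bourdaud and Meyer [BM91] that taking absolute values is bounded in such energies.

Index the coordinates by $0,\dots,n$, where $n=2^k$. For $0\le j\le k$, let $\mathcal D_j$ be the partition of $[0,n]$ into $2^j$ equal intervals. For $I=[a,b]$, let $\Delta_Ix=x_{(a+b)/2}-(x_a+x_b)/2$. Define $A$ by
$$x^TAx=x_0^2+x_n^2+\sum_{j=0}^{k-1}\Big(\frac{16}7\Big)^j\sum_{I\in\mathcal D_j}(\Delta_Ix)^2 .$$
This matrix has $O(n)$ nonzero entries and norm $n^{O(1)}$. Recovering $x$ by successive midpoint interpolation shows that $\|x\|_\infty\le(k+1)\|x\|_A$. So $A$ is positive definite with condition number $n^{O(1)}$.

**Lemma E.1.** *Let $g(x)=x|x|$. For all real $a$, $m$ and $b$,*
$$\Big(m-\frac{a+b}2\Big)\Big(g(m)-\frac{g(a)+g(b)}2\Big)\ge\frac16\big(|m-a|^3+|b-m|^3\big)-\frac7{96}|b-a|^3 .$$

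*Proof.* By homogeneity, symmetry and continuity, we may take $a=u-1$, $b=u+1$ and $m=u+\delta$ with $\delta\ge0$. The second factor on the left has derivative $2|u+\delta|-2\max(1,|u|)$ in $u$. For $\delta\le2$ its minimum is $2\delta-1$, attained at $u=1-\delta$. For $\delta\ge2$ its minimum is $\delta^2/2+1$, attained at $u=-\delta/2$. So the left side minus the right side is at least
$$\begin{cases}(\delta-\frac12)^2&\text{if }0\le\delta\le1,\\[2pt]-\frac13\delta^3+2\delta^2-2\delta+\frac7{12}&\text{if }1\le\delta\le2,\\[2pt]\frac16\delta^3+\frac7{12}&\text{if }\delta\ge2.\end{cases}$$
The middle expression equals $1/4$ at $\delta=1$ and increases on $[1,2]$. ∎

*Proof of Theorem 1.4.* For real $x$, let $\Sigma_j=(16/7)^j\sum_{[a,b]\in\mathcal D_j}|x_b-x_a|^3$. By Lemma E.1, level $j$ contributes at least $\frac7{96}(\Sigma_{j+1}-\Sigma_j)$ to $g(x)^TAx$. The sum telescopes, so
$$g(x)^TAx\ge|x_0|^3+|x_n|^3-\tfrac7{96}|x_n-x_0|^3\ge0 .$$
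Hence, for $t>0$,
$$\|x\|_3^3\le g(x)^T(x+tAx)\le\|x\|_3^2\,\|x+tAx\|_3 .$$
By Fact 2.1, $A$ is $3$-accretive.

Now consider three vectors: $\mathbf 1$, the vector $u$ with $u_i=i/n$, and the vector $f$ that equals $1/n$ at odd indices and $0$ at even ones. Then
$$\|\mathbf 1\|_A^2=2,\qquad\|u\|_A^2=1,\qquad\|f\|_A^2\ge\frac{(32/7)^{k-1}}{n^2}=\frac7{32}\Big(\frac87\Big)^k .$$
For $i\ne j$, the matrix $\left(\begin{smallmatrix}1&1\\u_i&u_j\end{smallmatrix}\right)$ has determinant at least $1/n$ in absolute value and norm at most $2$. Its least singular value is therefore at least $1/(2n)$. So every vector $c$ supported on two coordinates satisfies
$$|c^*f|^2\le2\|c\|^2/n^2\le8\big(|c^*\mathbf 1|^2+|c^*u|^2\big).$$
The matrix $H$ is a sum of terms $cc^*$ of this form. Therefore
$$\|f\|_A^2\le\|f\|_H^2\le8\big(\|\mathbf 1\|_H^2+\|u\|_H^2\big)\le24\kappa .$$
This gives $\kappa=\Omega(n^{\log_2(8/7)})$, and $\log_2(8/7)>0.19$. ∎
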